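\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Sc}{{\bf S}^1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\fq}{\mathfrak q}
\newcommand{\rn}{{\bf r}_n}
\newcommand{\bU}{{\bf U}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}

\title{The Poisson boundary of a non-projective group of diffeomorphisms of the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Poisson boundary of a non-elementary group of $C^3$ diffeomorphisms of the circle is a space of affine structures on the circle minus finitely many points, unless the group is conjugate to a group of projective transformations. No discreteness is assumed.
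\end{abstract}

\section{Introduction}

Let $G$ be a countable group of orientation-preserving diffeomorphisms of the circle $\Sc={\bf R}/{\bf Z}$. We assume that $G$ is \emph{non-elementary}: it leaves no probability measure invariant. A random walk on $G$ then converges, in a suitable sense, to a point of a finite quotient of the circle~\cite{DKN}. The problem considered here is to describe everything that the walk remembers at infinity, that is, its Poisson boundary.

Deroin~\cite{D} proved that this point is all that is remembered when $G$ is locally discrete in a strong sense, under moment conditions. His theorem extends Ledrappier's work on discrete groups of matrices~\cite{L}. It fails for general groups. For finitely supported walks, the entropy of the circle is at most the absolute value of the Lyapunov exponent~\cite[Theorem 1.1]{HJX}, so the circle is too small for a free group generated by diffeomorphisms close to the identity. Answering a question of~\cite{D}, Gilabert Vio, Kravaris and Silva~\cite{GKS} showed that it is also too small for Thompson's group $T$, and for every minimal proximal action which is not topologically free. These results leave open what the Poisson boundary is.

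Our purpose is to compute it with no discreteness hypothesis. After an affine rescaling, the inverse of a long random product converges on the complement of a finite set. The limit is an affine structure on this complement. We prove that this structure is the whole Poisson boundary, for every group of class $C^3$ which is not conjugate to a group of projective transformations.

The proof starts from the entropy criterion, as in~\cite{D}. If the affine structure is not the Poisson boundary, then typical products have exponentially many other typical products close to them. For a discrete group this is already a contradiction. In general, we cut a long product into blocks and observe it twice, with the same blocks but with independent short words inserted between them. A perturbation of the blocks that is invisible in both observations would give a linear relation between infinitesimal symmetries of three independent affine structures. Such relations force the group to be projective. Hence the two observations essentially determine the blocks, and an entropy inequality shows that the growth rate $\Delta$ of the near coincidences satisfies $2\Delta\leq\Delta$.

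\subsection{Affine structures as a probabilistic boundary}

We write $Lg=g''/g'$ for the logarithmic derivative, and we put
\[ g^*\theta=Lg+g'\cdot\theta\circ g, \qquad\text{so that}\qquad L(f\circ g)=g^*Lf. \]
Let $\cB$ be the set of pairs $b=(F,\theta)$, where $F\subset\Sc$ is finite and non-empty and $\theta$ is a $C^1$ function on $\Sc\setminus F$. Such a pair is an \emph{affine structure} on $\Sc\setminus F$, whose charts are the local solutions of $L\Phi=\theta$. We give $\cB$ the $\sigma$-algebra generated by $F$ and the values of $\theta$. Diffeomorphisms of class $C^3$ act on $\cB$ by $g\cdot(F,\theta)=(g(F),(g^{-1})^*\theta)$. We say that diffeomorphisms $f_n$ \emph{converge} to $(F,\theta)$ if, on every compact subset of $\Sc\setminus F$, the derivative $f_n'$ tends uniformly to $0$ and $Lf_n$ tends to $\theta$ in the $C^1$ norm.

Throughout the paper, $G\subset\mathrm{Diff}^3_+(\Sc)$ is countable and non-elementary, and $\mu$ is a probability measure whose support generates $G$ as a semigroup. We assume that
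\begin{equation}\label{eq:moment}
H(\mu)=-\sum_g\mu(g)\log\mu(g)<\infty \qquad\text{and}\qquad \sum_g\mu(g)\log\|g\|<\infty,
\end{equation}
where $\|g\|\geq1$ is the largest of the uniform norms of the first three derivatives of $g$ and of $g^{-1}$. If $G$ is finitely generated, both conditions hold as soon as $\mu$ has a finite first moment for the word length.

Let $\rn=g_1\cdots g_n$, where the $g_n$ are independent with law $\mu$. We will see in Section~\ref{s:boundary} that $\rn^{-1}$ converges almost surely to a point $b=(F,\theta)$ of $\cB$. If $\nu$ is the law of $b$, then $(\cB,\nu)$ is a $(G,\mu)$-boundary. The set $F$ alone is the boundary point constructed in~\cite{DKN}.

\subsection{Statement of the results}

We call $G$ \emph{projective} if it is conjugate, by a $C^3$ diffeomorphism, to a subgroup of the $k$-fold covering of $\mathrm{PSL}(2,{\bf R})$ acting on the $k$-fold covering of ${\bf RP}^1$, for some $k\geq1$.

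\begin{theorem}\label{t:main}
Let $G$ be a countable non-elementary group of orientation-preserving $C^3$ diffeomorphisms of the circle. Let $\mu$ be a probability measure which satisfies~\eqref{eq:moment} and whose support generates $G$ as a semigroup. If $G$ is not projective, then $(\cB,\nu)$ is the Poisson boundary of $(G,\mu)$.
\end{theorem}

Thus the bounded $\mu$-harmonic functions on $G$ are exactly the functions $g\mapsto\int\varphi(g\cdot b)\,d\nu(b)$ with $\varphi\in L^\infty(\nu)$. The circle quotient is the Poisson boundary if and only if $\theta$ is a measurable function of $F$. For the simple random walk on a non-projective free group, the theorem says that almost every infinite reduced word can be read from its limit affine structure, however close to the identity the generators are.

Projective groups have to be excluded. For them $\theta$ is always a function of $F$, and the entropy bound recalled above shows that the circle is too small for some dense subgroups of $\mathrm{PSL}(2,{\bf R})$. Their boundaries belong to the theory of linear groups; see~\cite{L,K1,CFFT} for discrete groups and~\cite{BS} for rational matrices.

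The next statement replaces discreteness. For $C>0$, let $\cN_C$ be the set of all $\gamma\in\mathrm{Diff}^2_+(\Sc)$ with $|L\gamma|_\infty\leq C$. Define
\[ \Delta_n(C)=\sup H(W\mid T), \]
where the supremum is over the pairs $(W,T)$ of random variables, both of law $\mu^{*n}$, such that $W\in\cN_C\,T\,\cN_C$ almost surely. This number measures how much of a random product is lost when it is known only up to diffeomorphisms of bounded distortion on both sides.

\begin{theorem}\label{t:delta}
Under the standing assumptions on $G$ and $\mu$, the following hold.
\begin{enumerate}
\item If $\Delta_n(1)=o(n)$, then $(\cB,\nu)$ is the Poisson boundary of $(G,\mu)$.
\item If $G$ is not projective, then $\Delta_n(C)=o(n)$ for every $C\geq1$.
\end{enumerate}
\end{theorem}

Theorem~\ref{t:main} follows at once. The second part characterizes non-projective groups. Indeed, in $\mathrm{PSL}(2,{\bf R})$ the norm of a matrix determines it up to rotations on both sides, so for a projective group $\Delta_n(C)=H(\mu^{*n})-O(\log n)$ when $C$ is large.

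\subsection{Earlier ideas used in the proof}

The convergence of the logarithmic derivative along contracting compositions is classical. For analytic iterated function systems, B\'ar\'any, Kolossv\'ary and Troscheit~\cite{BKT} use its limits to study exponential separation. In the piecewise affine setting, the analogous object is Kaimanovich's limit configuration of jumps of the slope~\cite{K2}.

The first part of Theorem~\ref{t:delta} combines the distortion argument of~\cite{D} with Kaimanovich's use of the past and the future of the walk~\cite{K1}. Locating the walk with side information of small entropy is the method of Chawla, Forghani, Frisch and Tiozzo~\cite{CFFT}. The proof of Lemma~\ref{l:free} adapts a standard argument on stationary measures of linear groups, which goes back to Furstenberg~\cite{F}. The second part of Theorem~\ref{t:delta} is akin to the exact overlaps problem for self-similar measures, recently solved in~\cite{OAI,KK}. The principle that near coincidences of random products must produce entropy comes from Hochman's work on that problem~\cite{H}. We use no result from these last three papers.

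\section{Entropy criterion}\label{s:entropy}

Let $h=\lim\frac1nH(\mu^{*n})$ be the asymptotic entropy, and let $h_\nu$ be the Furstenberg entropy of a $(G,\mu)$-boundary with limit point $b$. Then $H(\rn\mid b)=H(\mu^{*n})-nh_\nu$, and the boundary is the Poisson boundary if and only if $h_\nu=h$; see~\cite{Der,KV} and~\cite[Section 4]{K1}. So the criterion reads
\begin{equation}\label{eq:criterion}
H(\rn\mid b)=o(n).
\end{equation}

We need three elementary estimates. Put
\[ \psi(\eps)=\inf_{t>0}\Big(t\eps+\sum_g\mu(g)\max\big(0,-\log\mu(g)-t\big)\Big). \]
This function is non-decreasing, and it tends to $0$ with $\eps$ because $H(\mu)<\infty$.

\begin{lemma}\label{l:entropy}
\begin{enumerate}
\item[(a)] Let $U$ have law $\mu^{*n}$, and let $A$ be an event of probability at most $\eps$. The variable equal to $U$ on $A$, and to a dummy symbol elsewhere, has entropy at most $\log2+n\psi(\eps)$.
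\item[(b)] An integer-valued variable $Z$ satisfies $H(Z)\leq\log(1+\mathbb E|Z|)+3$.
\item[(c)] Let $U,Y^1,Y^2$ be discrete variables of finite entropy, with $Y^1$ and $Y^2$ conditionally independent given $U$. For $j=1,2$, draw $U^j$ from the conditional law of $U$ given $Y^j$, using fresh randomness. Then
\[ H(U\mid Y^1)+H(U\mid Y^2)\leq H(U\mid Y^1,Y^2)+H(U^2\mid U^1). \]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) After enlarging the probability space, write $U=g_1\cdots g_n$ with independent factors of law $\mu$. By Gibbs' inequality,
\[ \mathbb P(A)H(U\mid A)\leq\mathbb E\big[-\log\mu^{*n}(U);A\big]\leq\sum_k\mathbb E\big[-\log\mu(g_k);A\big]\leq n\psi(\eps). \]

(b) Apply Gibbs' inequality to the probability on ${\bf Z}$ proportional to $e^{-|k|/a}$, where $a=1+\mathbb E|Z|$.

(c) Write $I$ for mutual information. Conditional independence, and then the data processing inequality, give
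\[ I(U;Y^1)+I(U;Y^2)-I(U;Y^1,Y^2)=I(Y^1;Y^2)\geq I(U^1;U^2). \]
Since $U^2$ has the law of $U$, the right-hand side is $H(U)-H(U^2\mid U^1)$. Expanding the left-hand side gives the result.
\end{proof}

\section{Affine distortion: construction of the boundary}\label{s:boundary}

Let $\check\mu(g)=\mu(g^{-1})$. By a \emph{left walk} we mean a sequence ${\bf l}_n=h_n\cdots h_1$ whose increments $h_n$ are independent, all of law $\mu$ or all of law $\check\mu$. Let $F$ be the set of points having no neighborhood $I$ for which the length $|{\bf l}_n(I)|$ tends to $0$ exponentially fast. Malicet~\cite[Theorems A and D]{M} proved the following for any random walk by circle homeomorphisms with no common invariant probability: \emph{$F$ is almost surely finite, and any given point is almost surely outside $F$.} The set $F$ is non-empty, since the circle cannot be covered by finitely many shrinking arcs.

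\begin{proposition}\label{p:limit}
Almost surely, ${\bf l}_n$ converges to a point $(F,\theta)$ of $\cB$.
\end{proposition}

\begin{proof}
By~\eqref{eq:moment} and the Borel--Cantelli lemma, $\log\|h_n\|=o(n)$ almost surely. Hence $|Lh_n|_{C^1}\leq2\|h_n\|^4$ grows subexponentially. Let $I$ be an arc such that $|{\bf l}_n(I)|$ decays exponentially. The oscillation of $\log{\bf l}_n'$ on $I$ is at most $\sum_k|Lh_{k+1}|_\infty|{\bf l}_k(I)|<\infty$. So ${\bf l}_n'$ decays exponentially, uniformly on $I$. It follows that
\[ L{\bf l}_n=\sum_{k<n}{\bf l}_k'\cdot(Lh_{k+1})\circ{\bf l}_k \]
converges uniformly on $I$. The derivative of the $k$-th term is
\[ {\bf l}_k'\cdot L{\bf l}_k\cdot(Lh_{k+1})\circ{\bf l}_k+({\bf l}_k')^2\cdot(Lh_{k+1})'\circ{\bf l}_k, \]
which also decays exponentially. So the convergence holds in $C^1(I)$.
\end{proof}

Let $\nu$ be the law of the limit when the increments have law $\check\mu$, and let $\check\nu$ be its law when they have law $\mu$. The sequence $\rn^{-1}$ is a left walk of the first kind. Its limit satisfies
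\[ b(g_1,g_2,\ldots)=g_1\cdot b(g_2,g_3,\ldots). \]
Therefore $\nu$ is $\mu$-stationary and $(\cB,\nu)$ is a $(G,\mu)$-boundary. In the same way $\check\nu$ is $\check\mu$-stationary. By Fubini's theorem, independent points of law $\nu$ or $\check\nu$ almost surely have disjoint sets $F$.

The expectation $m$ of the uniform measure on $F$ is a stationary measure on the circle. By the martingale theorem, $\rn m$ converges to the uniform measure on $F$. This identifies $F$ with the boundary point of~\cite{DKN}.

We will use a countable system of neighborhoods for the convergence to $\cB$. Let $K$ be a finite union of closed arcs with rational endpoints, $\vartheta$ a trigonometric polynomial with rational coefficients, and $\rho>0$ a rational number. The associated \emph{window} $\cU\subset G\cup\cB$ consists of
\begin{itemize}
\item the elements $f\in G$ such that $f'<\rho$ on $K$ and $|Lf-\vartheta|_{C^1(K)}<\rho$;
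\item the points $(F,\theta)\in\cB$ such that $F\cap K=\emptyset$ and $|\theta-\vartheta|_{C^1(K)}<\rho$.
\end{itemize}
If $f_n$ converges to $b\in\cU$, then $f_n\in\cU$ for $n$ large. Moreover, every $b=(F,\theta)$ belongs to a sequence of windows $\cU_k$ whose sets $K_k$ exhaust $\Sc\setminus F$ and with $\rho_k\to0$. We say that these windows \emph{shrink} to $b$. In this case any sequence $f_k\in\cU_k\cap G$ converges to $b$. For any $(F_k,\theta_k)\in\cU_k$, the functions $\theta_k$ tend to $\theta$ uniformly on compact subsets of $\Sc\setminus F$.

The \emph{measure} of a family of $p$-tuples of windows, for a measure on $\cB^p$, is the measure of the union of the corresponding products.

\begin{lemma}\label{l:windows}
Let $\nu_1,\ldots,\nu_p\in\{\nu,\check\nu\}$, and consider a finite family of $p$-tuples of windows of measure $>1-\eps$ for $\nu_1\otimes\cdots\otimes\nu_p$. The following holds for every large enough $\ell$. Let $({\bf l}^j_k)_k$, $1\leq j\leq p$, be left walks on one probability space, with limits $b_j$ of law $\nu_j$. Assume that the $p$ strings formed by their first $\ell$ increments are independent. Then, with probability $>1-\eps$, some tuple $(\cU_1,\ldots,\cU_p)$ of the family satisfies $b_j\in\cU_j$ and ${\bf l}^j_k\in\cU_j$ for all $j$ and all $k\geq\ell$.
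\end{lemma}

\begin{proof}
Fix a left walk with limit $b$ and a window $\cU$. Up to a probability tending to $0$ as $\ell\to\infty$, the event $\{b\in\cU\}$ coincides with $\{b\in\cU\text{ and }{\bf l}_k\in\cU\text{ for all }k\geq\ell\}$. In the same sense it coincides with an event depending only on the first $\ell$ increments. Only finitely many windows are involved. So the probability in the statement differs from the measure of the family by a quantity tending to $0$, uniformly over the allowed joint laws.
\end{proof}

\section{Matching affine structures: proof of the first part of Theorem~\ref{t:delta}}\label{s:matching}

For $\gamma\in\mathrm{Diff}^2_+(\Sc)$, let
\[ |\gamma|=\max\big(\sup_x d(\gamma(x),x),\ |\gamma'-1|_\infty,\ |\gamma''|_\infty\big). \]
The chain rule shows that
\begin{equation}\label{eq:small}
|\gamma_1|,|\gamma_2|\leq D\leq\tfrac1{10}\quad\Longrightarrow\quad \gamma_1,\ \gamma_1\gamma_2^{-1},\ \gamma_1^{-1}\gamma_2\in\cN_{3D}.
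\end{equation}
Fix $C_0\geq1$. We say that $\gamma$ \emph{respects} a window $\cU$ in either of the following cases:
\begin{itemize}
\item $f\gamma\tilde f^{-1}\in\cN_{C_0}$ for some $f,\tilde f\in\cU\cap G$;
\item $\gamma\in G$ and $\gamma\cdot\tilde b=b$ for some $b,\tilde b\in\cU\cap\cB$.
\end{itemize}

\begin{lemma}\label{l:matching}
Let $\eta,\eps>0$. There are $\delta>0$ and a finite family of pairs of windows, of measure $>1-\eps$ for $\check\nu\otimes\nu$, with the following property. Suppose that $\gamma$ respects both windows of one of these pairs, and that $d(\gamma(y),y)\leq\delta$ and $|\log\gamma'(y)|\leq\delta$ at some point $y$. Then $|\gamma|\leq\eta$.
\end{lemma}

\begin{proof}
There are countably many windows. So it suffices to show that any $b_1=(F_1,\theta_1)$ and $b_2=(F_2,\theta_2)$ with $F_1\cap F_2=\emptyset$ lie in a pair of windows having the property for some $\delta>0$. If not, take windows shrinking to $b_1$ and $b_2$, take $\delta=1/k$, and let $\gamma_k,y_k$ be counterexamples. We may assume that $y_k\to y$. We will show that $\gamma_k\to\id$ in the $C^2$ topology, a contradiction.

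Fix $j\in\{1,2\}$. There are functions $\varphi_k,\tilde\varphi_k$, both tending to $\theta_j$ uniformly on compact subsets of $\Sc\setminus F_j$, such that $\gamma_k^*\varphi_k=\tilde\varphi_k$. In the second case of the definition, they are the functions defining $b$ and $\tilde b$. In the first case, write $f\gamma_k=\alpha\tilde f$ with $\alpha\in\cN_{C_0}$, and take $\varphi_k=Lf$ and $\tilde\varphi_k=L\tilde f+\tilde f'\cdot L\alpha\circ\tilde f$.

Suppose that $z_k\to z\notin F_j$, that $\gamma_k(z_k)\to z$ and that $\gamma_k'(z_k)\to1$. Let $J\subset\Sc\setminus F_j$ be a compact arc with $z$ in its interior. Solve $L\Phi_k=\varphi_k$ and $L\tilde\Phi_k=\tilde\varphi_k$ on $J$ with
\[ \Phi_k(\gamma_k(z_k))=\tilde\Phi_k(z_k)=0,\qquad \Phi_k'(\gamma_k(z_k))=1,\qquad \tilde\Phi_k'(z_k)=\gamma_k'(z_k). \]
Both sequences converge in $C^2(J)$ to the same chart of $b_j$. We have $\Phi_k\circ\gamma_k=\tilde\Phi_k$ on the component of $z_k$ in $J\cap\gamma_k^{-1}(J)$. Hence, on any compact subset of the interior of $J$, we have $\gamma_k=\Phi_k^{-1}\circ\tilde\Phi_k$ for $k$ large, and this tends to $\id$ in $C^2$. So $\gamma_k\to\id$ in $C^2$ near every point of the component of $z$ in $\Sc\setminus F_j$.

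Every point lies outside $F_1$ or outside $F_2$. Therefore the open set of points near which $\gamma_k\to\id$ in $C^2$ contains $y$ and is closed. It is the whole circle.
\end{proof}

We now prove the first part of Theorem~\ref{t:delta}. Fix $\eps>0$, apply Lemma~\ref{l:matching} with $C_0=1$ and $\eta=1/10$, and number the pairs of windows starting from $1$. The point $b'=\rn^{-1}\cdot b$ has law $\nu$ and is independent of $\rn$. Let $a$ be the number of the first pair containing $(\rn,b')$, or $0$ if there is none. Read from right to left, $\rn$ is the $n$-th position of a left walk with limit law $\check\nu$. By Lemma~\ref{l:windows}, $\mathbb P(a=0)<\eps$ for $n$ large. Put
\[ y=\rn^{-1}(0)\in[0,1),\qquad \lambda=\log(\rn^{-1})'(0). \]
Let $S$ record $a$, $\lfloor y/\delta\rfloor$, $\lfloor\lambda/\delta\rfloor$, and the value of $\rn$ when $a=0$. By~\eqref{eq:moment} we have $\mathbb E|\lambda|=O(n)$, so Lemma~\ref{l:entropy} gives
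\[ H(S)\leq n\psi(\eps)+O(\log n). \]

Let $\tilde{\bf r}_n$ be a conditionally independent copy of $\rn$ given $(b,S)$, and mark with a tilde the quantities attached to it. Put $\gamma=\rn^{-1}\tilde{\bf r}_n$. If $a=0$ then $\gamma=\id$. Otherwise
\[ \rn\gamma\tilde{\bf r}_n^{-1}=\id,\qquad\gamma\cdot\tilde b'=b',\qquad\gamma(\tilde y)=y,\qquad\log\gamma'(\tilde y)=\lambda-\tilde\lambda, \]
so $|\gamma|\leq1/10$ by Lemma~\ref{l:matching}. In both cases $\tilde{\bf r}_n\in\rn\,\cN_1$. Hence
\[ \Delta_n(1)\geq H(\tilde{\bf r}_n\mid\rn)\geq H(\tilde{\bf r}_n\mid\rn,b,S)=H(\rn\mid b,S)\geq H(\rn\mid b)-H(S). \]
If $\Delta_n(1)=o(n)$, this gives~\eqref{eq:criterion}, because $\eps$ is arbitrary. \qed

\section{Vector fields and projective structures}\label{s:fields}

This is the section where projective groups are excluded.

\begin{lemma}\label{l:projective}
If $G$ preserves a non-zero finite-dimensional space of $C^2$ vector fields on the circle, then $G$ is projective.
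\end{lemma}

\begin{proof}
Let $\Lambda$ be the unique minimal closed invariant set of $G$. It has no isolated point, and it is contained in every non-empty closed invariant set~\cite{Ghys}. In the first two steps, $E\neq0$ is any invariant finite-dimensional space of vector fields of class $C^1$.

\medskip
\emph{Step 1: no non-zero element of $E$ vanishes on a neighborhood of a point of $\Lambda$.} Let $E_x$ be the subspace of fields vanishing near $x$. We have $E_y\supset E_x$ for $y$ close to $x$, and $\dim E_x$ is constant along orbits. By minimality $\dim E_x$ is constant on $\Lambda$, so $E_x$ is locally constant on $\Lambda$. It takes finitely many values there, and a normal subgroup $G_0$ of finite index preserves each level set. The group $G_0$ is non-elementary. Its unique minimal set is $G$-invariant, hence equal to $\Lambda$. So $E_x$ is the same invariant subspace $E_0$ for all $x\in\Lambda$. The union of the supports of the fields of $E_0$ is closed, invariant and disjoint from $\Lambda$. It is therefore empty.

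\medskip
\emph{Step 2: $E$ has no common zero, and $\dim E$ is $2$ or $3$.} By~\cite[Th\'eor\`eme F]{DKN} (Th\'eor\`eme D in the arXiv version), some $f\in G$ has fixed points, all of them hyperbolic. Iterating a non-fixed point of $\Lambda$ forwards and backwards, we find fixed points $p,q\in\Lambda$ with $f'(p)<1<f'(q)$. Let $R$ be the automorphism $\xi\mapsto(\xi\circ f)/f'$ of $E$. Then $(R\xi)(p)=\xi(p)/f'(p)$, and $(R\xi)'(p)=\xi'(p)$ if $\xi(p)=0$.

Let $J$ be a small closed arc around $p$, contracted by $f$. The iterates of $f$ have bounded distortion on $J$. So if $\xi(p)=\xi'(p)=0$, then $R^n\xi\to0$ uniformly on $J$. By Step 1, the uniform norm on $J$ is a norm on $E$. Hence all the eigenvalues of $R$ on the subspace $\{\xi(p)=\xi'(p)=0\}$ have modulus $<1$. Counting multiplicities, $R$ has at most one eigenvalue of modulus $>1$ and at most one of modulus $1$. The same argument for $f^{-1}$ at $q$ shows that it has at most one of modulus $<1$. Thus $\dim E\leq3$.

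If $E$ had a common zero, all its fields would vanish on $\Lambda$, and so would their derivatives. All the eigenvalues of both $R$ and $R^{-1}$ would then have modulus $<1$, which is absurd. So there is no common zero. It follows that $1/f'(p)$ and $1/f'(q)$ are two distinct eigenvalues of $R$.

\medskip
\emph{Step 3.} Suppose now that $E$ consists of $C^2$ fields. The brackets span an invariant space $[E,E]$ of $C^1$ fields. It is non-zero: otherwise all the fields of $E$ would be proportional near $p$, contradicting Steps 1 and 2. If $\dim E=2$, then $[E,E]$ has dimension $1$, contradicting Step 2. So $\dim E=3$. Step 2 applied to $E+[E,E]$ shows that $E$ is a Lie algebra.

Near any point, some field of $E$ is equal to $\partial_t$ in a $C^3$ coordinate $t$. Since $E$ is stable under $\partial_t$, its elements solve a linear differential equation with constant coefficients, and are analytic in $t$. In particular a field of $E$ is determined by its germ at any point. By Lie's classification of transitive finite-dimensional algebras of analytic vector fields on the line, $E$ is spanned locally by $\partial_u$, $u\partial_u$ and $u^2\partial_u$, for a suitable increasing coordinate $u$. Two such coordinates differ by a M\"obius map. They define a $G$-invariant projective structure of class $C^3$.

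The holonomy of this structure acts trivially on $\mathfrak{sl}(2,{\bf R})$, because the fields of $E$ are globally defined. So the holonomy is trivial. The developing map is then a finite covering $\Sc\to{\bf RP}^1$, and the elements of $G$ are lifts of M\"obius maps.
\end{proof}

For $b=(F,\theta)\in\cB$, let $\fq(b)$ be the space of $C^2$ vector fields $\xi$ on the whole circle such that
\begin{equation}\label{eq:affine}
(\xi'+\theta\xi)'=0\qquad\text{on }\Sc\setminus F.
\end{equation}
This equation says that $\xi$ is affine in the charts of $b$. Hence $\fq(b)$ is finite-dimensional, and $\fq(g\cdot b)=g_*\fq(b)$. We call a triple $(b_1,b_2,b_3)$ \emph{free} if the sets $F_j$ are pairwise disjoint and the sum $\fq(b_1)+\fq(b_2)+\fq(b_3)$ is direct.

When the $F_j$ are disjoint, any three solutions of the equations~\eqref{eq:affine} whose sum vanishes off $F_1\cup F_2\cup F_3$ extend to $C^2$ fields on the circle. So the conditions considered in the next lemma are rank conditions on solutions of linear differential equations, which can be tested at rational points. In particular they are measurable.

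\begin{lemma}\label{l:free}
Suppose that $G$ is not projective, and let $\nu_1,\nu_2,\nu_3\in\{\nu,\check\nu\}$. Then $\nu_1\otimes\nu_2\otimes\nu_3$-almost every triple is free.
\end{lemma}

\begin{proof}
Otherwise, with positive probability, one of the three spaces meets the sum of the other two non-trivially. Assume that its point has law $\nu$; the other case is the same, with $\check\mu$ in place of $\mu$. By Fubini's theorem, there is a finite-dimensional space $E_1$ of $C^2$ fields such that $\nu\{b:\fq(b)\cap E_1\neq0\}>0$.

Let $\mathcal E$ be the span of the images of $E_1$ under $G$. It is invariant and has countable dimension. For a finite-dimensional subspace $E\subset\mathcal E$, put
\[ w(E)=\nu\{b:\ 0\neq\fq(b)\cap\mathcal E\subset E\}. \]
Exhausting $\mathcal E$ by finite-dimensional subspaces, we find one with $w(E)>0$. Let $k$ be the least dimension for which this happens. The events attached to two distinct subspaces of dimension $k$ meet in a null set. So among the subspaces of dimension $k$, the function $w$ attains its positive maximum on a finite non-empty family. Stationarity gives $w(E)=\sum_g\mu(g)\,w(g_*^{-1}E)$, so this family is $G$-invariant. The sum of its members contradicts Lemma~\ref{l:projective}.
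\end{proof}

The next lemma is the non-linear form of freeness that we will use.

\begin{lemma}\label{l:contraction}
Suppose that $G$ is not projective, and let $\eps>0$. There are $\eta\in(0,\frac1{10}]$ and a finite family of triples of windows, of measure $>1-\eps$ for both $\check\nu\otimes\check\nu\otimes\nu$ and $\nu\otimes\nu\otimes\check\nu$, with the following property. If $(f_1,f_2,f_3)\in G^3$ lies in one of these triples, if $|\gamma_1|,|\gamma_2|\leq\eta$, and if $\gamma_3=\gamma_1\gamma_2^{-1}$, then
\[ \max(|\gamma_1|,|\gamma_2|)\leq\frac1{10}\max_{1\leq j\leq3}\big|L(f_j\gamma_jf_j^{-1})\big|_\infty . \]
\end{lemma}

\begin{proof}
By Lemma~\ref{l:free}, it suffices to show that every free triple $(b_1,b_2,b_3)$ lies in a triple of windows having the property for some $\eta>0$. If not, there are sequences $f_j\to b_j$ and $\gamma_j$, whose index we omit, such that
\[ s=\max(|\gamma_1|,|\gamma_2|)\to0\qquad\text{and}\qquad|L\alpha_j|_\infty<10s,\quad\text{where }\alpha_j=f_j\gamma_jf_j^{-1}. \]
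The three functions $u_j=(\gamma_j-\id)/s$ are bounded in $C^2$. After extraction, $u_j$ converges in $C^1$ to some $\xi_j$. Since $\gamma_1=\gamma_3\gamma_2$, we have
\begin{equation}\label{eq:sum}
u_1=u_3\circ\gamma_2+u_2,
\end{equation}
and so $\xi_1=\xi_2+\xi_3$.

Take the logarithmic derivative of $f_j\gamma_j=\alpha_jf_j$ and divide by $s$. This gives
\[ \frac{u_j''}{\gamma_j'}+u_j'\cdot Lf_j\circ\gamma_j+\frac{Lf_j\circ\gamma_j-Lf_j}{s}=f_j'\cdot\frac{L\alpha_j\circ f_j}{s}. \]
Consider a compact subset of $\Sc\setminus F_j$. There the right-hand side tends uniformly to $0$, because $f_j'\to0$. Since $Lf_j\to\theta_j$ in $C^1$, the second and third terms on the left tend uniformly to $\xi_j'\theta_j$ and $\xi_j\theta_j'$. Hence $u_j\to\xi_j$ in $C^2$ locally on $\Sc\setminus F_j$, and $\xi_j$ satisfies~\eqref{eq:affine} there.

A point of the circle belongs to at most one of the sets $F_j$. Near it, two of the sequences $u_j$ converge in $C^2$, and by~\eqref{eq:sum} so does the third. Therefore $u_j\to\xi_j$ in $C^2$ on the whole circle, and $\xi_j\in\fq(b_j)$. By the choice of $s$, one of $\xi_1,\xi_2$ has $C^2$ norm $1$. The relation $\xi_1=\xi_2+\xi_3$ contradicts freeness.
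\end{proof}

\section{Two observations of the same blocks: proof of the second part of Theorem~\ref{t:delta}}\label{s:two}

Suppose that $G$ is not projective. Fix $C\geq1$ and write $\Delta_n=\Delta_n(C)$. Choose $C_0\geq1$ such that $\cN_{C_0}$ contains $\cN_C\cN_C^{-1}$ and $\cN_C^{-1}\cN_C$.

Let $\eps>0$. The other constants are chosen in the following order. Lemma~\ref{l:contraction} gives $\eta$ and a family of triples of windows. Lemma~\ref{l:matching}, applied to $C_0$, $\eta$ and $\eps$, gives $\delta$ and a family of pairs, which we number starting from $1$. Next, $\ell\geq2$ is chosen so that Lemma~\ref{l:windows} applies to these families. Finally we take $n\geq\ell$ and a much larger integer $M$, and we write
\[ M=N(n+\ell)+\ell',\qquad\ell\leq\ell'<n+2\ell. \]
The constants implicit in $O(\cdot)$ depend neither on $n$ nor on $M$.

\subsection{One observation}

Take independent variables $U_1,\ldots,U_N$ of law $\mu^{*n}$, which we call the \emph{blocks}, $V_0,\ldots,V_{N-1}$ of law $\mu^{*\ell}$, and $V_N$ of law $\mu^{*\ell'}$. Put $\bU=(U_1,\ldots,U_N)$. The product
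\[ W=V_0\,U_1V_1\,U_2V_2\cdots U_NV_N \]
has law $\mu^{*M}$. Choose a pair $(W,T)$ as in the definition of $\Delta_M$, with $H(W\mid T)\geq\Delta_M-1$. We take $T$ conditionally independent of the factors given $W$. For each possible value of $(W,T)$, fix $\alpha,\beta\in\cN_C$ such that $W=\alpha T\beta$.

For $0\leq t\leq2N+1$, let $P_t$ be the product of the first $t$ factors of $W$. We call $t$ a \emph{cut}; the block $U_i$ lies between the cuts $2i-1$ and $2i$. Put
\[ Q_t=W^{-1}P_t,\qquad y_t=P_t^{-1}\alpha(0)\in[0,1),\qquad\lambda_t=\log(P_t^{-1}\alpha)'(0). \]
For $1\leq t\leq2N$, let $a_t$ be the number of the first pair of windows containing $(P_t,Q_t)$, or $0$ if there is none. The elements $P_t$ and $Q_t$ are independent positions of left walks at times at least $\ell$, with limit laws $\check\nu$ and $\nu$. So $\mathbb P(a_t=0)<\eps$. Let $S$ record
\begin{itemize}
\item the elements $V_0,\ldots,V_N$;
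\item the integers $a_t$, $\lfloor y_t/\delta\rfloor$ and $\lfloor\lambda_t/\delta\rfloor$ for $1\leq t\leq2N$;
\item the block $U_i$, whenever $a_{2i-1}=0$ or $a_{2i}=0$.
\end{itemize}
We have $|\lambda_0|\leq C$. Also $|\lambda_t-\lambda_{t-1}|\leq|\log X'|_\infty$, where $X$ is the $t$-th factor, and this has expectation $O(n)$. Apply Lemma~\ref{l:entropy}(b) to the successive differences of $\lfloor\lambda_t/\delta\rfloor$, and Lemma~\ref{l:entropy}(a) to the recorded blocks. We get
\begin{equation}\label{eq:HS}
H(S)\leq N\big(n\psi(2\eps)+O(\log n)\big)+O(n).
\end{equation}
The \emph{observation} is the variable $Y=(T,S)$. Since $\bU$ and $S$ determine $W$,
\begin{equation}\label{eq:one}
H(\bU\mid Y)\geq H(W\mid T,S)\geq\Delta_M-1-H(S).
\end{equation}

An \emph{outcome} is a value of the factors and of $T$ which has positive probability. When two outcomes are compared, the second is marked with a tilde.

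\begin{lemma}\label{l:gauge}
Suppose that two outcomes give the same observation. Then there are diffeomorphisms $\gamma_0,\ldots,\gamma_{2N+1}$ such that
\begin{equation}\label{eq:gauge}
\gamma_s\,\tilde P_s^{-1}\tilde P_t=P_s^{-1}P_t\,\gamma_t\qquad\text{for all }s,t.
\end{equation}
Moreover $\gamma_0,\gamma_{2N+1}\in\cN_{C_0}$, and $|\gamma_t|\leq\eta$ whenever $1\leq t\leq2N$ and $a_t\neq0$.
\end{lemma}

\begin{proof}
Put $\gamma_t=P_t^{-1}\alpha\,\tilde\alpha^{-1}\tilde P_t$. Then~\eqref{eq:gauge} holds. We have $\gamma_0=\alpha\tilde\alpha^{-1}$, and $\gamma_{2N+1}=\beta^{-1}\tilde\beta$ because $T=\tilde T$. Suppose that $a_t\neq0$. Since
\[ P_t\gamma_t\tilde P_t^{-1}=\gamma_0\qquad\text{and}\qquad Q_t\gamma_t\tilde Q_t^{-1}=\gamma_{2N+1}, \]
the map $\gamma_t$ respects both windows of the pair number $a_t$. Furthermore $\gamma_t(\tilde y_t)=y_t$ and $\log\gamma_t'(\tilde y_t)=\lambda_t-\tilde\lambda_t$. So Lemma~\ref{l:matching} applies.
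\end{proof}

\subsection{Two observations}

We now perform this construction twice. The blocks $\bU$ are the same in both copies. The elements $V_i$, and the randomness used to draw $T$, are independent in the two copies. We distinguish the copies by a superscript $j=1,2$. The observations $Y^1$ and $Y^2$ are conditionally independent given $\bU$.

Draw $\bU^j$ from the conditional law of $\bU$ given $Y^j$, as in Lemma~\ref{l:entropy}(c). Then $\bU$ and $\bU^j$ come from two outcomes with the same observation. For each $i$, either $U_i$ is recorded in $S^j$, and then $U^j_i=U_i$, or Lemma~\ref{l:gauge} gives $U_i^j=\gamma_{2i-1}^{-1}U_i\gamma_{2i}$ with $|\gamma_{2i-1}|,|\gamma_{2i}|\leq\eta$. By~\eqref{eq:small}, it follows that $U_i^2\in\cN_C\,U_i^1\,\cN_C$. Both variables have law $\mu^{*n}$, so
\begin{equation}\label{eq:resample}
H(\bU^2\mid\bU^1)\leq\sum_iH(U_i^2\mid U_i^1)\leq N\Delta_n.
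\end{equation}

The main point is that the two observations together almost determine the blocks.

\begin{lemma}\label{l:two}
There is a number $c_n$, independent of $M$, such that
\[ H(\bU\mid Y^1,Y^2)\leq N\big(n\psi(7\eps)+\log2\big)+c_n. \]
\end{lemma}

\begin{proof}
Fix a finite set $A\subset G$ with $\mu^{*n}(A)>1-\eps$. Call the block $U_i$ \emph{active} if the following four conditions hold.
\begin{enumerate}
\item[(i)] $U_i\in A$.
\item[(ii)] $a^j_{2i-1}\neq0$ and $a^j_{2i}\neq0$ for $j=1,2$.
\item[(iii)] Some triple $(\cU_1,\cU_2,\cU_3)$ of our family satisfies $U_i^{-1}\in\cU_3$, and $(P^j_s)^{-1}P^j_{2i-1}\in\cU_j$ for $j=1,2$ and all $s<2i-1$.
\item[(iv)] Some triple $(\cU_1,\cU_2,\cU_3)$ of our family satisfies $U_i\in\cU_3$, and $(P^j_s)^{-1}P^j_{2i}\in\cU_j$ for $j=1,2$ and all $s>2i$.
\end{enumerate}
Write all the factors as products of independent elements of law $\mu$. The elements in (iii) are positions, at times at least $\ell$, of three left walks with limit laws $\check\nu,\check\nu,\nu$. The first $\ell$ increments of these walks come from $V^1_{i-1}$, $V^2_{i-1}$ and $U_i$, so they are independent. By Lemma~\ref{l:windows}, (iii) fails with probability less than $\eps$. The same is true of (iv), with limit laws $\nu,\nu,\check\nu$. Altogether, a block is inactive with probability less than $7\eps$.

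Since $A$ is finite, there is an integer $r$, independent of $M$, such that
\begin{equation}\label{eq:r}
U,\tilde U\in A,\quad\gamma\tilde U=U\bar\gamma,\quad|\gamma|,|\bar\gamma|\leq2^{-r}C_0\qquad\Longrightarrow\qquad U=\tilde U.
\end{equation}
Let $S^*$ record which blocks are active, the values of the inactive blocks, and the values of the first $r$ and the last $r$ active blocks. By Lemma~\ref{l:entropy}(a),
\[ H(S^*)\leq N\big(n\psi(7\eps)+\log2\big)+2r\log\#A. \]
So it suffices to show that $(Y^1,Y^2,S^*)$ determines $\bU$.

Consider two outcomes of the double construction with the same value of $(Y^1,Y^2,S^*)$. Lemma~\ref{l:gauge} gives diffeomorphisms $\gamma_t^1$ and $\gamma_t^2$. Let $t_1<\cdots<t_{2p}$ be the cuts at the two ends of the active blocks, and put $t_0=0$ and $t_{2p+1}=2N+1$. Define
\[ D_k=\max\big(|\gamma^1_{t_k}|,|\gamma^2_{t_k}|\big)\quad(1\leq k\leq2p),\qquad D_0=D_{2p+1}=C_0. \]
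By (ii), $D_k\leq\eta$ for $1\leq k\leq2p$. We claim that for these values of $k$,
\begin{equation}\label{eq:half}
D_k\leq\tfrac12\max(D_{k-1},D_{k+1}).
\end{equation}

Suppose that $k$ is odd, so that an active block $U_i$ lies between $t_k$ and $t_{k+1}$. For $j=1,2$, put $f_j=(P^j_{t_{k-1}})^{-1}P^j_{t_k}$. This is a product of elements $V^j$ and of inactive blocks, so it is the same for the two outcomes. By~\eqref{eq:gauge},
\[ f_j\,\gamma^j_{t_k}\,f_j^{-1}=\gamma^j_{t_{k-1}}\qquad(j=1,2). \]
Again by~\eqref{eq:gauge}, $\tilde U_i=(\gamma^j_{t_k})^{-1}U_i\,\gamma^j_{t_{k+1}}$ for both values of $j$. Eliminating $\tilde U_i$ and setting $f_3=U_i^{-1}$, we obtain
\[ f_3\,\big(\gamma^1_{t_k}(\gamma^2_{t_k})^{-1}\big)\,f_3^{-1}=\gamma^1_{t_{k+1}}(\gamma^2_{t_{k+1}})^{-1}. \]
By~\eqref{eq:small} and Lemma~\ref{l:gauge}, the logarithmic derivatives of the three right-hand sides are bounded by $3\max(D_{k-1},D_{k+1})$. By (iii), Lemma~\ref{l:contraction} applies to $(f_1,f_2,f_3)$, and it gives~\eqref{eq:half}.

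When $k$ is even, the active block $U_i$ lies between $t_{k-1}$ and $t_k$. We take $f_j=(P^j_{t_{k+1}})^{-1}P^j_{t_k}$ and $f_3=U_i$. The same identities hold with $k-1$ and $k+1$ exchanged, and we use (iv).

All the $D_k$ are at most $C_0$. By~\eqref{eq:half} and induction on $m$, we get $D_k\leq2^{-m}C_0$ whenever $m\leq k\leq2p+1-m$. So (i) and~\eqref{eq:r} give $U_i=\tilde U_i$ for every active block other than the first $r$ and the last $r$. All the remaining blocks are recorded in $S^*$. Hence $\bU=\tilde\bU$.
\end{proof}

We can now conclude. Insert~\eqref{eq:one}, \eqref{eq:resample} and Lemma~\ref{l:two} into Lemma~\ref{l:entropy}(c):
\[ 2\big(\Delta_M-1-H(S)\big)\leq N\Delta_n+N\big(n\psi(7\eps)+\log2\big)+c_n. \]
Divide by $M\geq Nn$, use~\eqref{eq:HS}, and let $M$ tend to infinity with $n$ fixed. This gives
\[ 2\limsup_{M\to\infty}\frac{\Delta_M}{M}\leq\frac{\Delta_n}{n}+3\psi(7\eps)+O\Big(\frac{\log n}{n}\Big). \]
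Letting $n$ tend to infinity, and then $\eps$ tend to $0$, we find
\[ 2\limsup_{n\to\infty}\frac{\Delta_n}{n}\leq\liminf_{n\to\infty}\frac{\Delta_n}{n}. \]
Since $0\leq\Delta_n\leq nH(\mu)$, both sides vanish. This completes the proof of Theorem~\ref{t:delta}, and hence of Theorem~\ref{t:main}. \qed

\section{Open questions}

\begin{enumerate}
\item The limit affine structure still exists for groups of class $C^2$ or $C^{1+\tau}$, under suitable moment conditions. Is it the Poisson boundary for non-projective groups in these regularities? The third derivative is used in an essential way in Section~\ref{s:fields}.

\item Suppose that $\mu$ is finitely supported and that $G$ is analytic. Is the boundary point almost surely determined by $F$ and finitely many derivatives of $\theta$ at finitely many points?

\item Without the logarithmic moment in~\eqref{eq:moment}, the proof of Proposition~\ref{p:limit} breaks down. What is the Poisson boundary of an arbitrary measure of finite entropy on a non-projective group?

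\item The question of~\cite{D} on Malliavin's Brownian motion is not addressed here, since our argument needs both smoothness and finite entropy. Is there an analogue of Theorem~\ref{t:main} for smooth stochastic flows on the circle?
\end{enumerate}

\end{document}
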